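\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Rk}[Lemma]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Eps}{\varepsilon}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ey}{\mathbf{e}_y}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
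\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\lin}{\mathrm{lin}}

\begin{document}

\title{Existence of Gravity Water Waves That Are Quasiperiodic in Space
and Time in Two and Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An irregular sea is usually described as a sum of plane waves with
unrelated wave vectors, each moving at its own speed. We prove that most
small finite sums of this kind are the leading terms of exact solutions
of the gravity water wave equations. The solutions are smooth, exist for
all time, and are quasiperiodic in both space and time. The result holds
for any number of waves, in two and three dimensions, and in any depth,
finite or infinite. When there are more waves than horizontal dimensions,
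the solutions generically have no spatial period and are not steady in
any frame. The proof combines estimates for the quasiperiodic
Dirichlet--Neumann Operator, a construction of high--frequency quasimodes,
and a multiscale analysis on an unbounded phase space.
\end{abstract}

\section{Introduction}

Oceanographers and engineers represent the surface of the sea by
superpositions
\begin{equation}\label{Eqn:Sea}
\eta(x,t)\approx\sum_{l=1}^d a_l\cos\big(k_l\cdot x-\Omega(k_l)t+\phi_l\big)
\end{equation}
of solutions of the linearized equations. Formal corrections to
\eqref{Eqn:Sea} have long been computed, in Eulerian \cite{LH,MF} and in
Lagrangian \cite{NCG} variables. These expansions contain divisors which
come arbitrarily close to zero, so they do not tell us whether the
nonlinear equations have solutions that keep the form \eqref{Eqn:Sea} for
all time. For typical wave vectors such a solution would be neither
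periodic nor decaying in space, but quasiperiodic.

Spatially quasiperiodic water waves were formulated and computed in two
dimensions by Wilkening \& Zhao \cite{WZ1,WZ2}. With three dimensions in
view, Nicholls, Wilkening \& Zhao \cite{NWZ} defined the quasiperiodic
Dirichlet--Neumann Operator (DNO) and proved its analyticity. Ifrim,
Wilkening \& Zhao \cite{IWZ} then proved local well--posedness in two
dimensions; see also \cite{ABZ} for nondecaying data. The existence of
spatially quasiperiodic waves which evolve periodically or
quasiperiodically in time is posed as a problem in Berti's survey
\cite{Berti}. Steady traveling waves with surface tension give examples.
They were found in finite depth by Iooss \& Kirchg\"assner \cite{IK} (see
also \cite{GM}) and recently in infinite depth by He, Xiao \& Cao
\cite{HXC}. In these waves all components are locked to a single speed.

Much more is known for spatially periodic waves. Time--quasiperiodic
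gravity waves were constructed in two dimensions in \cite{BBHM,BFM,FG}. In
three dimensions, Iooss \& Plotnikov \cite{IP1,IP2} constructed steady
doubly periodic waves, and Feola, Montalto \& Terracina \cite{FMT}
constructed time--quasiperiodic waves on generic tori for most finite
depths. In all of these works the spatial frequencies form a lattice. For
\eqref{Eqn:Sea} they are typically dense, and so are the linear
eigenfrequencies. Solutions quasiperiodic in both space and time were
constructed by Wang \cite{Wang} for semilinear Schr\"odinger equations on
the line.

In this contribution we prove that, for most small amplitudes and almost
all wave vectors, \eqref{Eqn:Sea} is the leading term of an exact
quasiperiodic solution with slightly shifted frequencies
(Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:Main}). To our knowledge
these are the first global solutions of the water wave problem which are
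genuinely quasiperiodic in space and are not steady in any frame.

The proof belongs to the method of Craig \& Wayne \cite{CW} and Bourgain
\cite{B05}. In particular, the plan of finding a nonresonant annulus by
semialgebraic geometry and then applying Cartan's estimate is Bourgain's
\cite{B07}; see also \cite{JLS}. That argument concerns bounded
perturbations and a compact phase space, and we have neither. We deal with
the quasilinear terms by using Lagrangian variables, which make the
transport operator constant, and by constructing very accurate quasimodes
at high frequency. The quasimodes rely on the sublinear dispersion
relation, as do the normal forms of \cite{BBHM,FMT}. We deal with the
unbounded phase space by an elimination argument which compares the speeds
at which resonances move when the wave vectors vary.

In \S~\ref{Sec:WWP} we state the equations and the results. In
\S~\ref{Sec:DNO} we estimate the DNO and reduce the linearized problem to
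a scalar operator. The Newton scheme is defined in \S~\ref{Sec:Newton},
the small divisors are treated in \S~\ref{Sec:Small}, and the proof is
completed in \S~\ref{Sec:Exist}. Appendix~\ref{Sec:App} contains the
proof of the high--frequency estimate.

\section{The Water Wave Problem}\label{Sec:WWP}

An ideal fluid occupies the region $-h<y<\eta(x,t)$, where $x\in\R^n$,
$n\in\{1,2\}$, and $0<h\le\infty$. We normalize gravity to one. The
velocity potential $\varphi$ is harmonic in the fluid, with
$\partial_y\varphi=0$ at $y=-h$, or $\nabla\varphi\to0$ as $y\to-\infty$
if $h=\infty$. At the free surface $y=\eta$,
\begin{equation}\label{Eqn:WWP}
\partial_t\eta+\nabla_x\eta\cdot\nabla_x\varphi=\partial_y\varphi,
\qquad
\partial_t\varphi+\tfrac12|\nabla\varphi|^2+\eta=0 .
\end{equation}
The linear dispersion relation is $\Omega(k)=(|k|\tanh(h|k|))^{1/2}$, or
$\Omega(k)=|k|^{1/2}$ if $h=\infty$.

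\subsection{Quasiperiodic Solutions}

Let $K\in\R^{d\times n}$ have rows $k_1,\dots,k_d$, and let
$\T^d=(\R/2\pi\Z)^d$. We seek solutions with bounded potential such that
\begin{equation}\label{Eqn:QP}
\eta(x,t)=\tilde\eta(Kx-\tilde\omega t),\qquad
\varphi(x,\eta(x,t),t)=\tilde\psi(Kx-\tilde\omega t),
\end{equation}
where $\tilde\eta,\tilde\psi\in C^\infty(\T^d)$ and $\tilde\omega\in\R^d$.
We write $|X|$ for the Lebesgue measure of a set $X$.

\begin{Thm}\label{Thm:Main}
Let $n\in\{1,2\}$, $d\ge1$, $0<h\le\infty$ and $A\ge1$. Let
$\cK\subset\R^{d\times n}$ be a compact set of matrices whose rows are
nonzero and distinct. For all sufficiently small $\Eps>0$ and every
$a\in[\Eps/|\log\Eps|,\Eps]^d$ there is a set $\cK_\infty\subset\cK$ with
\[
|\cK\setminus\cK_\infty|\le C|\log\Eps|^{-A}
\]
such that, for $K\in\cK_\infty$, \eqref{Eqn:WWP} has a solution of the
form \eqref{Eqn:QP} with
$|\tilde\omega_l-\Omega(k_l)|\le C\Eps^{1/2}$ and, for every $m$,
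\begin{equation}\label{Eqn:Main}
\Big\|\tilde\eta(\alpha)-\sum_{l=1}^d a_l\cos\alpha_l\Big\|_{C^m}
+\Big\|\tilde\psi(\alpha)-\sum_{l=1}^d
\frac{a_l}{\Omega(k_l)}\sin\alpha_l\Big\|_{C^m}\le C_m\Eps^{3/2}.
\end{equation}
The constants do not depend on $\Eps$, $a$ or $K$. Every translate of
$(\tilde\eta,\tilde\psi)$ on $\T^d$ also gives a solution.
\end{Thm}

\begin{Cor}\label{Cor:Main}
For almost every $K\in\R^{d\times n}$, the proportion of amplitudes
$a\in[0,\Eps]^d$ for which such a solution exists tends to one as
$\Eps\to0$. If $d>n$ and $\Eps$ is small, these solutions have no nonzero
spatial period and are not steady in any moving frame.
\end{Cor}

\begin{Rk}
The wave vectors are our parameters, so the theorem says nothing about a
prescribed $K$. In particular it does not contain the results of
\cite{BFM,FG,FMT}, where the $k_l$ lie in a lattice. We make no claim
about stability.
\end{Rk}

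By compactness we may take $\cK$ to be a small closed cube. Constants
$C,c>0$ may depend on $n,d,h,A,\cK$. Three large integers $C_D,C_0,C_1$
will be chosen in this order. Generic constants may depend on $C_D$ and
$C_0$ once these are fixed, but never on $C_1$. Finally $\Eps$ is taken
small in terms of all of them.

\subsection{Lagrangian Variables}\label{Sec:Lag}

We label the surface particles by $x'\in\R^n$ and seek their positions in
the form
\[
(x'+\bc t,0)+Y(\theta),\qquad Y=(\zeta,\eta):\T^d\to\R^n\times\R,
\qquad\theta=Kx'-\omega t,
\]
where $\bc\in\R^n$ is a drift. Let $\psi(\theta)$ and $V(\theta)$ be the
values of $\varphi$ and $\nabla\varphi$ at the particle. Here $V$ is
determined by $Y$ and $\psi$ through Laplace's equation. With
$\cD=-\omega\cdot\partial_\theta$ and $U=(Y,\psi,\omega,\bc)$, we shall
solve $F(U)=0$, where
\begin{equation}\label{Eqn:F}
F_1(U)=(\bc,0)+\cD Y-V,\qquad F_2(U)=\cD\psi-\tfrac12|V|^2+\eta .
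\end{equation}
The first equation says that the particles move with the fluid, and the
second is then Bernoulli's condition. If $Y$ is small, then
$\theta\mapsto\alpha=\theta+K\zeta(\theta)$ is a diffeomorphism of $\T^d$.
Since $\alpha=Kx-(\omega+K\bc)t$ at the particle, a zero of $F$ gives a
solution \eqref{Eqn:QP} with
\begin{equation}\label{Eqn:Euler}
\tilde\eta(\alpha)=\eta(\theta),\qquad\tilde\psi(\alpha)=\psi(\theta),
\qquad\tilde\omega=\omega+K\bc .
\end{equation}

We call $U$ \emph{symmetric} if it is real, $\zeta$ and $\psi$ are odd,
and $\eta$ is even. In that case $F_2$ and the horizontal parts of $V$ and
$F_1$ are even, while the vertical parts of $V$ and $F_1$ are odd. The
linear solution $U_\lin$ is symmetric, and is given by $\bc=0$,
$\omega_l=\Omega(k_l)$ and
\[
\eta=\sum_l a_l\cos\theta_l,\qquad
\psi=\sum_l\frac{a_l}{\omega_l}\sin\theta_l,\qquad
\zeta=-\sum_l\frac{a_lk_l}{\omega_l^2}\sin\theta_l .
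\]

\section{The Dirichlet--Neumann Operator}\label{Sec:DNO}

We use the Method of Transformed Field Expansions \cite{NR,NWZ}, in spaces
where the estimates are uniform in a Bloch wave vector $\xi$.

\subsection{Change of Variables}

Let $h_0=\min(1,h/2)$. Fix a smooth function $\chi(y)$ which equals one
near $0$ and vanishes for $y\le-h_0$. The map
$(x',y)\mapsto(x',y)+\chi(y)Y(\theta+Kx')$ takes the flat domain onto the
fluid. Let $J(\theta,y)$ be its Jacobian matrix at $x'=0$, and put
\[
I+Q=(\det J)J^{-1}J^{-T},\qquad
\nabla_\xi=(i\xi+K^T\partial_\theta,\ \partial_y),\qquad\xi\in\R^n .
\]
For sources $f^0,f^1$ on $\T^d\times[-h_0,0]$, extended by zero, we look
for a bounded weak solution of
\begin{equation}\label{Eqn:BVP}
\nabla_\xi\cdot\big((I+Q)\nabla_\xi u+f^1\big)+f^0=0\quad(-h<y<0),
\qquad u|_{y=0}=\psi,
\end{equation}
with $\partial_yu=0$ at $y=-h$ if $h<\infty$. For $f^0=f^1=0$ we set
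\[
G(\xi)\psi=\ey\cdot(I+Q)\nabla_\xi u|_{y=0},
\]
where $\ey$ is the vertical unit vector. When $\xi=0$ we have
$V=J^{-T}\nabla_0u|_{y=0}$. Let $\partial_1,\dots,\partial_n$ be the
components of $K^T\partial_\theta$. The tangent vectors of the surface are
$T_l=\mathbf e_l+\partial_lY$, and we define the normal $\cN$ by
$\cN\cdot Z=\det(T_1,\dots,T_n,Z)$. Then $G(0)\psi=\cN\cdot V$ is the DNO.

\subsection{Function Spaces}

Write $e_p(\theta)=e^{ip\cdot\theta}$. For $0\le\sigma\le2$ let
\[
\|f\|_{\sigma,k}=\sum_{p\in\Z^d}(1+|p|)^ke^{\sigma|p|^{1/4}}|\hat f_p|,
\qquad\|f\|_\sigma=\|f\|_{\sigma,0}.
\]
For functions of $(\theta,y)$, $|\hat f_p|$ means the norm in
$C([-h_0,0])$. These are Banach algebra norms. Let $\Pi_N$ be the
projection onto the modes $|p|\le N$; functions in its range have
\emph{degree} at most $N$. For $\sigma'<\sigma$,
\begin{equation}\label{Eqn:Smooth}
\|f-\Pi_Nf\|_{\sigma'}\le e^{-(\sigma-\sigma')N^{1/4}}\|f\|_\sigma,
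\qquad
\|f\|_{\sigma',k}\le C_k(\sigma-\sigma')^{-4k}\|f\|_\sigma .
\end{equation}
We measure $U$ and its increments by
\[
\tn{U}_\sigma=\Eps^{-1}\big(\|Y\|_{\sigma,3}+\|\psi\|_{\sigma,3}+|\bc|\big)
+|\omega| .
\]

\subsection{Elliptic Estimate}

\begin{Lemma}\label{Lem:Ell}
There is $r_0>0$ such that, if $k\le2$ and $\|Y\|_{\sigma,k+1}<r_0$, then
\eqref{Eqn:BVP} has a unique bounded solution, and
\[
\|\nabla_\xi u\|_{\sigma,k}\le C\big((1+|\xi|)\|\psi\|_{\sigma,k+1}
+\|f^0\|_{\sigma,k}+\|f^1\|_{\sigma,k}\big).
\]
The solution extends holomorphically to complex $Y$ with the same bound.
\end{Lemma}

\begin{proof}
First let $Q=0$ and consider one Fourier mode. After renaming $\xi+K^Tp$
we may take $p=0$. Put $\kappa=|\xi|$ and
$P(y)=\cosh(\kappa(y+h))/\cosh(\kappa h)$, or $P(y)=e^{\kappa y}$ if
$h=\infty$. Then
\begin{gather*}
u=P\psi+\int_{-h_0}^0\big\{\Gamma\,(f^0+i\xi\cdot f^1_x)
-f^1_y\,\partial_{y'}\Gamma\big\}\,dy',\\
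\Gamma(y,y')=\kappa^{-1}\sinh\big(\kappa|\max(y,y')|\big)\,P(\min(y,y')).
\end{gather*}
For $y\ne y'$ the functions $\kappa\Gamma$, $\partial_y\Gamma$,
$\partial_{y'}\Gamma$ and $\kappa^{-1}\partial_y\partial_{y'}\Gamma$ are
bounded by $Ce^{-\kappa|y-y'|}$. The jump of $\partial_{y'}\Gamma$
contributes $-f^1_y$ to $\partial_yu$. Hence, in supremum norms and for
all $\kappa\ge0$,
\begin{equation}\label{Eqn:Flat}
|\nabla_\xi u|\le C\big(\kappa|\psi|+|f^1|+(1+\kappa)^{-1}|f^0|\big).
\end{equation}
In general we add $Q\nabla_\xi u$ to $f^1$ and sum \eqref{Eqn:Flat} over
the modes. Since $Q$ is holomorphic in $Y$ and
$\|Q\|_{\sigma,k}\le C\|Y\|_{\sigma,k+1}$, a Neumann series gives the
solution and the estimate. For real $Y$, the difference of two bounded
solutions, multiplied by $e^{i\xi\cdot x'}$, corresponds to a bounded
harmonic function with zero boundary data. It vanishes by the maximum
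principle.
\end{proof}

It follows that $\Eps^{-1}F$, measured in $\|\cdot\|_\sigma$, has bounded
first and second derivatives on bounded sets for $\tn{\cdot}_\sigma$,
uniformly for small $\Eps$.

\subsection{Linearization}

Let $\beta=\cN_y/(1+\cD^2\eta)$, which at a solution is the reciprocal of
the Taylor coefficient. The next lemma is the Lagrangian form of the
familiar reduction by the good unknown \cite{Lannes}. We write $\simeq$
for equality up to terms which are bilinear in $\delta Y$ and
$\partial_\theta F(U)$, with coefficients bounded in $\|\cdot\|_\sigma$.

\begin{Lemma}\label{Lem:Lin}
Let $U$ be real with $\tn U_\sigma\le C$, and write $(f_1,f_2)=F'(U)v$.
\begin{itemize}
\item[(a)] If $v=(\delta Y,\phi+V\cdot\delta Y,0,0)$ and
$\nu=\cN\cdot\delta Y$, then
\[
\cN\cdot f_1\simeq\cD\nu-G(0)\phi,\qquad
f_2-V\cdot f_1\simeq\cD\phi+\nu/\beta .
\]
\item[(b)] If $v=(\delta Y,V\cdot\delta Y,-K\delta\bc,\delta\bc)$ with
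$\delta Y=\sum_lb_lT_l$, then
\[
f_1\simeq\sum_l(\cD b_l+\delta\bc_l)T_l,\qquad f_2\simeq V\cdot f_1 .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Let $H$ be the Hessian of $\varphi$ at the surface. It is symmetric and
traceless, and $\partial_lV=HT_l$. Also $\partial_l\psi=V\cdot T_l$.

In (a), the variation of $\varphi$ at fixed physical points is the bounded
harmonic function with trace $\phi$. If $V_\phi$ is its gradient at the
surface, then $\delta V=V_\phi+H\delta Y$. Therefore
\[
f_1=(\cD-H)\delta Y-V_\phi,\qquad
f_2-V\cdot f_1=\cD\phi+(\cD V+\ey)\cdot\delta Y .
\]
Differentiating \eqref{Eqn:F} gives
\begin{gather*}
\cD T_l=HT_l+\partial_lF_1,\qquad
(\cD V+\ey)\cdot T_l=\partial_lF_2-V\cdot\partial_lF_1,\\
(\cD V+\ey)\cdot\ey=1+\cD^2\eta-\ey\cdot\cD F_1 .
\end{gather*}
Up to terms linear in $\partial_\theta F$, the first identity gives
$\cD\cN=(\operatorname{tr}H)\cN-H\cN=-H\cN$, and the other two give
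$\cD V+\ey=\cN/\beta$. This proves (a), and also (b) when $\delta\bc=0$.
The variation $(\delta\omega,\delta\bc)=(-K\delta\bc,\delta\bc)$ changes
$\cD$ by $\sum\delta\bc_l\partial_l$. So it changes $F_1$ by
$\sum\delta\bc_lT_l$ and $F_2$ by $\sum\delta\bc_lV\cdot T_l$.
\end{proof}

Eliminating $\nu$ in (a) leaves the operator $-\cD\beta\cD-G(0)$. It is
the member $z=0$ of the family
\[
L_U(z)=(\tau+D)\beta(\tau+D)-G(\xi),\qquad
D=-i\omega\cdot\partial_\theta,\qquad z=(\tau,\xi)\in\R\times\R^n .
\]
We call $z$ a \emph{phase}. The family is covariant:
\begin{equation}\label{Eqn:Cov}
L_U(z)[e_qb]=e_q\,L_U(z+z_q)b,\qquad z_q=(\omega\cdot q,K^Tq).
\end{equation}
If $\tn U_\sigma,\tn{U'}_\sigma\le C$ and $\tau'$ is complex with
$|\tau-\tau'|\le1$, then Lemma~\ref{Lem:Ell} gives
\begin{subequations}
\begin{align}
\|L_U(z)1-(\tau^2-\Omega(\xi)^2)\|_\sigma&\le C\Eps(1+\tau^2+|\xi|),
\label{Eqn:L:a}\\
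\|L_U(\tau',\xi)b\|_\sigma&\le C(1+|z|)^2\|b\|_{\sigma,2},\label{Eqn:L:b}\\
\|(L_U(z)-L_{U'}(\tau',\xi))b\|_0
&\le C(1+|z|)^2(\tn{U-U'}_0+|\tau-\tau'|)\|b\|_{0,2}.\label{Eqn:L:c}
\end{align}
\end{subequations}

\subsection{Rational Approximation}

\begin{Lemma}\label{Lem:Rat}
For each integer $k\ge2$ there are maps $\hat F$ and $\hat L$ with the
following properties for $K\in\cK$, $|z|\le k$, $\tn U_\sigma\le C$, and
$U,b$ of degree at most $k$. The functions $\hat F(U)$ and $\hat L_U(z)b$
have degree at most $k^C$, and the second is linear in $b$. Their Fourier
coefficients are rational functions of $K$, $z$ and the coordinates of
$U$, of degree at most $k^C$, with a common nonvanishing denominator.
Moreover $\|(L_U(z)-\hat L_U(z))b\|_0\le e^{-k}\|b\|_0$, and $F-\hat F$
and its derivative in $U$ are bounded by $e^{-k}$ in $\|\cdot\|_\sigma$.
\end{Lemma}

\begin{proof}
The power series for $Q$, $J^{-T}$ and $\beta$, and the Neumann series in
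Lemma~\ref{Lem:Ell}, converge geometrically. We truncate them after $k^C$
terms. The result is polynomial in $U$, $K$, $z$ and the flat solution
operators at $k^C$ wave vectors $\xi'=\xi+K^Tp$, all with $|\xi'|\le k^C$.
The kernels of these operators, for $y,y'\in[-h_0,0]$, are polynomial in
$\xi'$ and entire of bounded exponential type in $\kappa=|\xi'|$, apart
from the denominator $\cosh(\kappa h)$ in finite depth. We replace the
entire functions by Taylor polynomials.

By Newman's theorem \cite{Newman}, there is an even rational function of
degree $O(m)$, without real poles, which is within $3e^{-\sqrt m}$ of
$|x|$ on $[-1,1]$. Rescaling it approximates $\kappa$ by a rational
function of $\xi'$. So any accuracy $\exp(-k^{C'})$ costs a degree
polynomial in $k$. The bounds hold for complex $U$, and Cauchy's estimate
controls the derivative.
\end{proof}

\section{The Newton Scheme}\label{Sec:Newton}

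\subsection{Semialgebraic Sets}

A set has \emph{complexity} at most $m\ge2$ if it is a Boolean combination
of sign conditions on at most $m$ polynomials of degree at most $m$. The
size of the coefficients plays no role. We use quantifier elimination in
the following form \cite[Ch.~14]{BPR}: a set defined by a first--order
formula in such polynomials has complexity at most $m^C$, where $C$
depends only on the total number of variables. That number will always be
bounded in terms of $n$ and $d$.

\begin{Lemma}\label{Lem:Sel}
Let $W\subset\cK\times\R^k$ be bounded, of complexity at most $m$, and let
$X$ be its projection to $\cK$. There is a map $f:X\to\R^k$ with graph in
$W$ which is $C^1$ on an open set of full measure in $X$, and whose
components satisfy
\[
|\{|\partial_Kf_l|>\Lambda\}|\le m^C\Lambda^{-1}\sup|f_l|
\qquad\text{for all }\Lambda>0 .
\]
\end{Lemma}

\begin{proof}
Choose the coordinates of $f(K)$ one at a time, each as the midpoint of
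the first connected component of the set of values still available. This
is a first--order definition, so the graph has complexity $m^C$. A
semialgebraic map is $C^1$ off a closed set of lower dimension. On a line
parallel to a coordinate axis, the points near which $f$ is $C^1$ and
where the derivative of $\pm f_l$ along the line exceeds
$\Lambda/\sqrt{dn}$ form at most $m^C$ intervals. Each has length at most
$2\sqrt{dn}\,\Lambda^{-1}\sup|f_l|$. Fubini's theorem gives the result.
\end{proof}

We call $f$ a \emph{selection} of $W$.

\subsection{A Recursive Lemma}

Put
\[
\ell_j=(3/2)^j|\log\Eps|,\qquad\Eps_j=e^{-\ell_j},\qquad
\sigma_j=1+\frac1{j+1},\qquad M_j=\lceil\ell_j^5\rceil .
\]
We define the Newton corrections by least squares, which makes them
rational in $K$. Let $\cK_0=\cK$. Let $U_0(K)$ be a Taylor polynomial in
$K$ of $U_\lin$, of order $C\ell_0$, such that $U_0-U_\lin$ and its
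$K$--derivative are at most $\Eps$ in $\tn{\cdot}_2$.

Suppose $U_j$ is defined on $\cK_j$. Take $\hat F$ from
Lemma~\ref{Lem:Rat} with $k=M_j$, and let $v_j(K)$ minimize
\[
\cQ_j(v)=\Eps^{-2}\|\hat F(U_j)+\hat F'(U_j)v\|_*^2+\Eps_j^2\tn v_*^2
\]
among symmetric $v$ of degree at most $M_j$. The starred norms are the
norms with index $\sigma_{j+1}$, with the $\ell^1$ sum of the weighted
coordinates replaced by the $\ell^2$ sum. On these finite--dimensional
spaces the two versions differ by a factor at most $\ell_j^C$. Set
$U_{j+1}=U_j+v_j$ and
\begin{equation}\label{Eqn:Kj}
\cK_{j+1}=\big\{K\in\cK_j:\ \cQ_j(v_j)\le\Eps_j^{3.8},\quad
\tn{\partial_Kv_j}_*\le\Eps_j^{0.8}\big\}.
\end{equation}

\begin{Lemma}\label{Lem:Recur}
The following statements hold.
\begin{itemize}
\item[(a)] For $j\le j'$ and $K\in\cK_{j'}$,
\begin{gather*}
\|F(U_j)\|_{\sigma_j}\le C\Eps\Eps_j,\qquad
\tn{U_{j'}-U_j}_{\sigma_{j'}}\le\Eps_j^{1/2},\\
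\tn{U_j-U_\lin}_{\sigma_j}+\tn{\partial_K(U_j-U_\lin)}_{\sigma_j}
\le\Eps^{1/2}.
\end{gather*}
\item[(b)] $U_j$ is a rational function of $K$ without poles on $\cK_j$.
Its degree in $K$, and the complexity of $\cK_j$, are at most
$\exp(C\log^2\ell_j)$.
\item[(c)] The $K\in\cK_j$ which satisfy the first inequality in
\eqref{Eqn:Kj} but not the second have measure at most $\Eps_j^{1/20}$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $F(U_0)=O(\Eps^2)$. On $\cK_{j+1}$ the norms of $v_j$ and
$\partial_Kv_j$ are at most $\ell_j^C\Eps_j^{0.9}$ and
$\ell_j^C\Eps_j^{0.8}$. Taylor's formula gives
$\|F(U_{j+1})\|_{\sigma_{j+1}}\le\Eps\ell_j^C\Eps_j^{1.8}
\le\Eps\Eps_{j+1}$. Part (a) follows by induction and summation.

The minimizer solves a positive definite linear system of size
$\ell_j^C$. By Cramer's rule, each step multiplies the degree in $K$ (over
a common denominator) by at most $\ell_j^C$. Since $j\le C\log\ell_j$, we
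get (b).

Where the first inequality in \eqref{Eqn:Kj} holds, each weighted
coordinate of $v_j$ is at most $\Eps_j^{0.9}$. Applying
Lemma~\ref{Lem:Sel} to its graph gives (c).
\end{proof}

It remains to show that the first inequality in \eqref{Eqn:Kj} holds for
most $K$ and all $j$. The source of transversality is that distinct waves
have distinct group velocities. Indeed, as a function of $|k|$, $\Omega$
is increasing and is a geometric mean of concave functions. It is analytic
and not affine, hence strictly concave. So $\nabla\Omega$ is injective on
$\R^n\setminus\{0\}$.

\begin{Lemma}\label{Lem:Trans}
Let $K\in\cK_j$, and let $\omega$ and $z_q$ be those of $U_j(K)$. If
$|\omega\cdot q|\le c|q|$, then
$|\lambda\,\partial_Kz_q|\ge c|q||\lambda|$ for every row vector
$\lambda=(\lambda_\tau,\lambda_\xi)$.
\end{Lemma}

\begin{proof}
The components of $\omega$ are bounded above and below, so $q$ has two
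components $q_l,q_m$ of size comparable to $|q|$. By
Lemma~\ref{Lem:Recur}(a),
\[
\lambda\,\partial_{k_l}z_q=q_l(\lambda_\tau\nabla\Omega(k_l)+\lambda_\xi)
+O(\Eps^{1/2}|q||\lambda|),
\]
and likewise for $m$. Since $\nabla\Omega(k_l)\ne\nabla\Omega(k_m)$, one
of these two vectors has length at least $c|q||\lambda|$.
\end{proof}

\section{Small Divisors}\label{Sec:Small}

\subsection{Local Inverses}

\begin{Def}
A \emph{local inverse} for $U$ at $z=(\tau,\xi)$ is a trigonometric
polynomial $b$. Its \emph{size} is $\|b\|_0$ and its \emph{error} is
$\|L_U(z)b-1\|_0$. For an integer $s\ge2$, called the \emph{level}, $z$ is
\emph{$s$--good} if it has a local inverse of size at most
$\exp(s^{C_1})$, degree at most $s^{C_1}+|\xi|^{1/2}$, and error at most
$e^{-s}$.
\end{Def}

By \eqref{Eqn:Cov}, a local inverse at $z_p$ gives an approximate
$p$--th column of $L_U(0)^{-1}$. Outside the region
\[
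\cH=\{(\tau,\xi):\tau^2\le2+2|\xi|\},
\]
the constant $(\tau^2-\Omega(\xi)^2)^{-1}$ is a local inverse of size at
most one and error at most $C\Eps$, by \eqref{Eqn:L:a}.

Levels up to $s_*=\ell_0/5$ will be trivial. For any level $s$, let $j(s)$
be the least $j$ with $\ell_j\ge(\log s)^{3C_1}$. For $s>s_*$ we put
\[
s_1=\lceil\log^2s\rceil,\qquad\delta_s=2e^{-s_1},\qquad
\varrho_s=\exp(-4s_1^{C_1}).
\]
Such an $s$ is large when $\Eps$ is small, so $\delta_s$ is smaller than
any fixed power of $1/s$. Also $\Eps_{j(s)}^{1/2}\le\varrho_s$. Either
$j(s)=0$ or $\ell_{j(s)}\le2(\log s)^{3C_1}$. In both cases the degrees of
$U_{j(s)}$ in $\theta$ and in $K$, and the complexity of $\cK_{j(s)}$, are
at most $s^2$. This is why the exponents below do not depend on $C_1$.

We call $\omega$ \emph{$s$--Diophantine} if
\[
|\omega\cdot q|\ge(\ell_0+|q|)^{-C_D},\qquad0<|q|\le s^8 .
\]
Let $\cE'_s$ be the set of $K\in\cK_{j(s)}$ for which the frequency of
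$U_{j(s)}$ satisfies $|\omega\cdot q|<2s^{-C_D}$ for some $0<|q|\le s^8$.
Lemmas~\ref{Lem:Trans} and~\ref{Lem:Sel}, applied to $\omega\cdot q$, give
$|\cE'_s|\le s^{C-C_D}$. We fix $C_D$ so that $|\cE'_s|\le s^{-A-1}$.

Suppose that $K\in\cK_{j'}$ lies in none of these sets, and that
$j'\ge j(s)$ with $s>s_*$. Then the frequency of $U_{j'}$ is
$s$--Diophantine. To see this for a given $q$, take the least level
$s'>s_*$ with $|q|\le(s')^8$, and compare $U_{j'}$ with $U_{j(s')}$ by
Lemma~\ref{Lem:Recur}(a).

\subsection{High--Frequency Estimate}

Fix $C_*$ so that $\|Y\|_{1,3}\le C_*\Eps$ for all the $U_j$. The
following result, proved in Appendix~\ref{Sec:App}, says that short waves
riding on $U$ obey a modified dispersion relation $\tau=\mu$.

\begin{Prop}\label{Prop:High}
If $C_0$ is large, then for each level $s>s_*$ there is a list of at most
$s^C$ pairs $(\cU,\mu)$ with the following properties. Each $\cU$ is a box
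in the variables $(\omega,K,\xi)$. Each $\mu$ is a real polynomial in
$(Y,\omega,K,\xi)$ of degree at most $Cs^2$. On $\cU$, for
$\|Y\|_{1,3}\le C_*\Eps$,
\begin{equation}\label{Eqn:mu}
|\mu|\le C|\xi|^{1/2},\qquad
|\partial_\omega\mu|+|\partial_K\mu|+\Eps\|\partial_Y\mu\|
\le s^C|\xi|^{1/2}.
\end{equation}
Let $U$ be any iterate whose frequency is $s$--Diophantine. Let $z\in\cH$
with $s^{C_0}\le|\xi|\le e^s$, and let $\exp(-s^{3/2})\le\delta\le1$.
Suppose that every phase $(\tau',\xi')=\pm(z+z_q)$ with
$|q|\le|\xi|^{1/2}$ satisfies
\[
|\tau'-\mu(Y,\omega,K,\xi')|>\delta
\quad\text{for all pairs with }(\omega,K,\xi')\in\cU .
\]
Then $z$ has a local inverse of size at most $|\xi|^C/\delta$, degree at
most $|\xi|^{1/2}$, and error at most $e^{-s}$.
\end{Prop}

\subsection{Elimination of Resonances}

Fix $s>s_*$ and $j=j(s)$. In this subsection $Y$, $\omega$ and $z_q$ are
those of $U_j(K)$. A \emph{sheet} is a semialgebraic set
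$\Sigma\subset\cK_j\times\R^{n+1}$, together with a rational function
$P(K,z)$ which is regular at each point of $\Sigma$ and satisfies $P=0$
and $dP\ne0$ there. We use two families.

The \emph{high sheets} are the graphs
$\tau=\mu(Y(K),\omega(K),K,\xi)$ over $(\omega(K),K,\xi)\in\cU$, with
$P=\tau-\mu$, and their images under $z\mapsto-z$.

For the second family, take $\hat L$ from Lemma~\ref{Lem:Rat} with
$k=3s^{C_0}$. Let $X_s$ be the set of $(K,z)\in\cK_j\times\cH$ such that
$|\xi|\le s^{C_0}$ and
\begin{equation}\label{Eqn:Xs}
\min_{\deg b\le s^{C_0}}\Big\{\exp(-2s_1^{C_1})\|b\|_{L^2}^2
+e^{2s_1}\|\hat L_{U_j}(z)b-1\|_{L^2}^2\Big\}>5,
\end{equation}
where $\T^d$ has measure one. The minimum is a rational function of
$(K,z)$, so $X_s$ has complexity at most $s^C$. Let $P$ run over the
nonzero polynomials describing $X_s$ and all their partial derivatives.
The \emph{low sheets} are the sets
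\[
\{K\in\cK_j,\ |z|\le3s^{C_0},\ P=0,\ dP\ne0\}.
\]
Every boundary point of $X_s$ with $K\in\cK_j$ lies on a low sheet. For
one of the describing polynomials vanishes there, to some finite order
$m$, and a suitable derivative of order $m-1$ has a simple zero.

Altogether there are at most $s^C$ sheets, each of complexity at most
$s^C$. We call $z$ \emph{resonant} for $K$ if $(K,z+(t,0))$ lies on a
sheet for some $|t|\le\delta_s$. Put $B=10(d+2)$.

\begin{Lemma}\label{Lem:Elim}
There are numbers $s^{2C_0+8}\le N_1<\dots<N_{n+2}$, each a fixed power of
$s$ with exponent independent of $C_1$, and a set $\cE''_s$ of measure at
most $Cs^{-A-1}$, such that the following hold for
$K\in\cK_j\setminus\cE''_s$.
\begin{itemize}
\item[(a)] No $z_q$ with $N_1\le|q|\le N_1^B$ is resonant.
\item[(b)] For every $z$ with $|z|\le2s^{C_0}$ there is $r\le n+2$ such
that no $z+z_q$ with $N_r\le|q|\le N_r^B$ is resonant.
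\end{itemize}
\end{Lemma}

\begin{proof}
\emph{Step 1: The sheets move slowly.} For a low sheet, take a selection
$z(K)$ of the part where $|\partial_KP|>\Lambda|\partial_zP|$.
Differentiating $P(K,z(K))=0$ gives $|\partial_Kz|>\Lambda$ almost
everywhere. So this part projects to a set of measure at most
$s^C/\Lambda$. We take $\Lambda$ to be a large power of $s$ and discard
these projections. For the remaining $K$, every point of every sheet
satisfies
\begin{equation}\label{Eqn:Slow}
\partial_zP\ne0,\qquad
|\partial_KP|\le s^C(1+|\xi|)^{1/2}|\partial_zP|,\qquad
|\tau|\le s^C(1+|\xi|)^{1/2}.
\end{equation}
For high sheets this follows from \eqref{Eqn:mu} and
Lemma~\ref{Lem:Recur}(a).

Suppose that $(K,z+z_q+(t,0))$ lies on a sheet, with $|z|\le2s^{C_0}$ and
$|t|\le\delta_s$. At this point define the row vectors
\[
\lambda=\partial_zP,\qquad g=\partial_KP+\lambda\,\partial_Kz_q .
\]
Let $N_1$ be a large power of $s$ and $|q|\ge N_1$. For the remaining $K$,
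\eqref{Eqn:Slow} gives $|\omega\cdot q|\le s^C|q|^{1/2}\le c|q|$. So
Lemma~\ref{Lem:Trans} applies, and with \eqref{Eqn:Slow} it gives
\begin{equation}\label{Eqn:Steep}
|g|\ge c|q||\lambda|>0 .
\end{equation}

\emph{Step 2: Proof of (a).} Fix $q$ and a sheet, let $z=0$, and take a
selection $t(K)$ of the admissible offsets. Differentiation gives
$g+\lambda_\tau\partial_Kt=0$, so $|\partial_Kt|>1$ for almost all $K$ not
yet discarded. Since $|t|\le\delta_s$, these $K$ have measure at most
$s^C\delta_s$. The sum over $q$ and the sheets is less than $s^{-A-1}$.

\emph{Step 3: Multiple resonances move slowly.} Suppose that
$N_1,\dots,N_r$ have been chosen. Fix sheets $\Sigma_l$ and sites $q_l$
with $N_l\le|q_l|\le N_l^B$, for $l\le r$. Let $W$ be the set of
$(K,z,t_1,\dots,t_r)$ with
\[
|z|\le2s^{C_0},\qquad|t_l|\le\delta_s,\qquad
(K,z+z_{q_l}+(t_l,0))\in\Sigma_l\quad(l\le r).
\]
A point of $W$ determines $\lambda_l$ and $g_l$ as in Step 1. Call the
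point \emph{slow} if there is a linear map $w:\R^{dn}\to\R^{n+1}$ with
\begin{equation}\label{Eqn:w}
|w|\le\Lambda_r,\qquad
|g_l+\lambda_lw|\le\delta_s^{1/2}|\lambda_l|\quad(l\le r).
\end{equation}
The points which are not slow form a set of complexity at most $s^C$,
whatever $\Lambda_r$ and the $q_l$ may be. Along a selection of this set,
\[
g_l+\lambda_l\,\partial_Kz=-\lambda_{l,\tau}\,\partial_Kt_l .
\]
So almost everywhere either $|\partial_Kz|>\Lambda_r$, or
$|\partial_Kt_l|>\delta_s^{1/2}$ for some $l$. By Lemma~\ref{Lem:Sel}, the
set projects to measure at most $s^C(\Lambda_r^{-1}+\delta_s^{1/2})$.

There are at most $(s^CN_r^{Bd})^r$ choices of sheets and sites. We take
$\Lambda_r\ge N_r$ to be a power of $s$ so large that the total measure is
at most $s^{-A-1}$, discard all these projections, and set
$N_{r+1}=s\Lambda_r$. We do this for $r=1,\dots,n+2$, and let $\cE''_s$
consist of everything discarded in Steps 1--3.

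\emph{Step 4: Proof of (b).} If (b) fails for some $K\notin\cE''_s$ and
some $z$, there are resonances $(\Sigma_r,q_r,t_r)$ for all $r\le n+2$.
Rescale each pair $(\lambda_r,g_r)$ so that $|\lambda_r|=1$. The first $r$
resonances give a slow point, and hence a map $w_r$ satisfying
\eqref{Eqn:w}. Put $w_0=0$ and $\Lambda_0=0$. By \eqref{Eqn:Steep},
\[
|g_r+\lambda_rw_{r-1}|\ge cN_r-\Lambda_{r-1}\ge2 .
\]
Choose a unit vector $x_r$ with $|(g_r+\lambda_rw_{r-1})x_r|\ge2$, and set
$y_r=(w_r-w_{r-1})x_r\in\R^{n+1}$. Then
\[
|\lambda_ry_r|\ge1,\qquad|\lambda_ly_r|\le2\delta_s^{1/2}\quad(l<r),
\qquad|y_r|\le2\Lambda_{n+2}.
\]
In the determinant of the $(n+2)\times(n+2)$ matrix $(\lambda_ly_r)$, the
diagonal term has modulus at least one. Every other term contains an entry
with $l<r$, and so is $O(s^C\delta_s^{1/2})$. The matrix is therefore
nonsingular. But its rank is at most $n+1$, which is a contradiction.
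\end{proof}

We now fix $C_1\ge3$ so that $N_{n+2}^B\le s^{C_1}$, and we set
\[
\cE=\bigcup_{s>s_*}(\cE'_s\cup\cE''_s),\qquad|\cE|\le C\ell_0^{-A}.
\]

\subsection{Large Deviations}

We say that $U$ satisfies $\mathrm{LD}(s)$ if, for every $|\xi|\le e^s$,
\[
|\{\tau:(\tau,\xi)\in\cH\text{ is not $s$--good for }U\}|\le e^{-s}.
\]

\begin{Lemma}\label{Lem:Annulus}
Let $s>s_*$, $j'\ge j=j(s)$ and $K\in\cK_{j'}\setminus\cE$. Suppose that
$U_j(K)$ satisfies $\mathrm{LD}(s_1)$. Let $z$ and $r$ be as in
Lemma~\ref{Lem:Elim}(b), or let $z=0$ and $r=1$. Then, for
$2N_r\le|q|\le N_r^B/2$, the phase $z+z_q$ formed with the frequency of
$U_{j'}$ has a local inverse for $U_{j'}$ of size at most
$\exp(2s_1^{C_1})$, degree at most $C|q|^{1/2}$, and error at most $1/4$.
\end{Lemma}

\begin{proof}
We have $\tn{U_{j'}-U_j}_0\le\varrho_s$. By \eqref{Eqn:L:c} it is enough
to treat $j'=j$ and obtain error $1/8$. Let $z'=(\tau',\xi')=z+z_q$. We
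may assume that $z'\in\cH$.

If $|\xi'|\ge s^{C_0}$, note that $|\xi'|\le C|q|\le e^s$. So all sites
within distance $|\xi'|^{1/2}$ of $q$ lie in the nonresonant annulus, and
Proposition~\ref{Prop:High} applies with $\delta=\delta_s$.

Let $|\xi'|\le s^{C_0}$. At an $s_1$--good phase the minimum in
\eqref{Eqn:Xs} is at most $1+4$. By $\mathrm{LD}(s_1)$, the section of
$X_s$ over $(K,\xi')$ has measure at most $\delta_s/2$. If $(K,z')$ were
in $X_s$, a shift of $\tau'$ by at most $\delta_s$ would therefore reach
the boundary of $X_s$, and $z'$ would be resonant. So the minimum in
\eqref{Eqn:Xs} is at most $5$. The minimizer has degree at most
$s^{C_0}\le|q|^{1/2}$, size at most $s^C\exp(s_1^{C_1})$, and error at
most $s^Ce^{-s_1}$.
\end{proof}

We need Cartan's estimate \cite[Ch.~I, Thm.~11]{Levin}. If $f$ is
holomorphic for $|\tau|\le2eR$ with $f(0)=1$, and $0<\gamma<1$, then
\begin{equation}\label{Eqn:Cartan}
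\log|f(\tau)|\ge-\Big(2+\log\frac{3e}{2\gamma}\Big)\log\sup|f|
\end{equation}
for $|\tau|\le R$, outside discs whose radii sum to at most $4\gamma R$.

\begin{Thm}\label{Thm:LD}
If $s\ge2$, $j'\ge j(s)$ and $K\in\cK_{j'}\setminus\cE$, then
$U=U_{j'}(K)$ satisfies $\mathrm{LD}(s)$.
\end{Thm}

\begin{proof}
We use induction on $s$. Suppose first that $s\le s_*$. Outside a set of
measure $e^{-s}$ we have $|\tau\pm\Omega(\xi)|\ge e^{-s}/4$. Then
$(\tau^2-\Omega(\xi)^2)^{-1}$ has size at most $16e^{2s}$, and by
\eqref{Eqn:L:a} its error is at most $C\Eps e^{3s}\le e^{-s}$.

Let $s>s_*$. If $|\xi|\ge s^{C_0}$, we apply Proposition~\ref{Prop:High}
with $\delta=\exp(-s^{3/2})$. The excluded $\tau$ have measure at most
$s^Ce^{ds/2}\delta\le e^{-s}$.

It remains to consider $|\xi|\le s^{C_0}$. Fix $z=(\tau_0,\xi)\in\cH$,
take $r$ from Lemma~\ref{Lem:Elim}(b), and put $N=N_r^B/2$. Let $P_c$,
$P_a$ and $P_o$ be the projections onto the core $|q|<2N_r$, the annulus
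$2N_r\le|q|\le N$, and the outer region $|q|>N$. The core has
$m\le CN_r^d$ sites.

\emph{Step 1: Choice of columns.} For $q$ in the annulus, let $b_q$ be
given by Lemma~\ref{Lem:Annulus}, which applies by the induction
hypothesis. Put $s_2=5s_1^{C_1}$, so that $s_2^{C_1}\le s$ and
$me^{-s_2}<\varrho_s/100$. By $\mathrm{LD}(s_2)$ there is a real $\tau_1$
with $|\tau_1-\tau_0|\le\varrho_s/100$ such that each core phase
$(\tau_1,\xi)+z_q$ is $s_2$--good or lies outside $\cH$. This gives local
inverses $b_q$ at these phases, of size at most $e^s$, degree at most
$N^{1/2}$, and error at most $1/4$. Define
\[
\cB e_q=e_qb_q\quad(|q|\le N),\qquad L=L_U(\tau,\xi),\qquad
E=(I-L\cB)P_a,
\]
for complex $\tau$ with $|\tau-\tau_0|\le\varrho_s$. By \eqref{Eqn:Cov}
and \eqref{Eqn:L:c}, $E$ has norm at most $1/3$ for $\|\cdot\|_0$.

We also use the norm
\[
\|f\|_w=\sum_q|\hat f_q|\exp\big(N^{-9/10}\min(|q|,N)\big).
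\]
By \eqref{Eqn:L:b}, $\|e_{-q}L\cB e_q\|_1\le\exp(CN^{1/8})$ for
$|q|\le N$. So the modes of $L\cB e_q$ at distance more than $N^{4/5}$
from $q$ have total mass at most $\exp(-N^{1/5}/2)$. The weight varies by
a factor $1+o(1)$ over the distance $N^{4/5}$, and by $\exp(N^{1/10})$ in
all. Hence $E$ has norm at most $1/2$ for $\|\cdot\|_w$, and
$\|L\cB e_q\|_w\le e^{2s}$ for $q$ in the core.

\emph{Step 2: Reduction to the core.} Set
\[
\cR=\cB(I-P_aE)^{-1}P_a,\qquad
\cP=I-L\cR=(I-P_a)\big(I+E(I-P_aE)^{-1}P_a\big).
\]
Then $\cP$ has norm at most $2$ for both norms, and $\cP P_c=P_c$. The
$m\times m$ matrix
\[
\cM(\tau)=P_c\cP L\cB P_c
\]
is holomorphic in $\tau$, with norm at most $2e^{2s}$ for $\|\cdot\|_0$.
By the choice of $\tau_1$, $\|\cM(\tau_1)-I\|\le1/2$, and so
$|\det\cM(\tau_1)|\ge2^{-m}$.

Apply \eqref{Eqn:Cartan} to $\det\cM(\tau_1+\cdot)/\det\cM(\tau_1)$ with
$R=\varrho_s/10$ and $\gamma=e^{-2s}$. With Cramer's rule this gives
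\[
\|\cM(\tau)^{-1}\|\le\exp(Cs^2m)\le\exp(N_r^{d+1})
\]
for real $|\tau-\tau_0|\le\varrho_s/20$, outside a set of measure
$\varrho_se^{-2s}$. For such $\tau$ let $b=(I-\cR L)\cB\cM^{-1}1$. Then
\[
Lb=\cP L\cB\cM^{-1}1=1+P_o\cP L\cB\cM^{-1}1 .
\]
By the weighted bounds, the error of $b$ is at most
$2\exp(2s+N_r^{d+1}-N^{1/10})$. This is less than $e^{-s}$ because
$B=10(d+2)$. The size of $b$ is at most $e^N$, and its degree is at most
$2N\le s^{C_1}$. So $(\tau,\xi)$ is $s$--good.

The section of $\cH$ over $\xi$ is covered by $s^C/\varrho_s$ such
intervals. The exceptional $\tau$ thus have measure at most
$s^Ce^{-2s}\le e^{-s}$.
\end{proof}

\section{Existence of Quasiperiodic Waves}\label{Sec:Exist}

The intervals $[2N_1,N_1^B/2]$ of consecutive levels $s>s_*$ overlap, so
they cover $[p_*,\infty)$ for some $p_*\le\ell_0^C$. For the sites below
$p_*$ we need one more condition. Let $\cE_*$ be the set of $K$ for which
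\begin{equation}\label{Eqn:Mel}
\Big|\sum_lp_l\Omega(k_l)\pm\Omega(K^Tp)\Big|<\ell_0^{-A}p_*^{-d}
\end{equation}
for some $p\in\Z^d$ with $1<|p|<p_*$.

If $p$ has a single nonzero component $p_l$, then concavity bounds the
left side below by $2\Omega(k_l)-\Omega(2k_l)\ge c$. Otherwise let
$p_lp_m\ne0$ with $l\ne m$. Since the cube $\cK$ is small, there is a unit
vector $e$ with $e\cdot(\nabla\Omega(k_l)-\nabla\Omega(k_m))\ge c$ on it.
Along lines with direction $(\delta k_l,\delta k_m)=(p_me,-p_le)$, the
vector $K^Tp$ is constant, while the sum in \eqref{Eqn:Mel} is monotone
with slope at least $c$ in modulus. Hence $|\cE_*|\le C\ell_0^{-A}$.

\subsection{The Linearized Equation}

\begin{Prop}\label{Prop:Step}
If $K\in\cK_j\setminus(\cE\cup\cE_*)$, there is a symmetric $v$ of degree
at most $M_j$ with
\[
\tn v_{\sigma_{j+1}}\le\Eps_j^{0.95},\qquad
\|F(U_j)+F'(U_j)v\|_{\sigma_{j+1}}\le\Eps\,\Eps_j^{1.95}.
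\]
\end{Prop}

\begin{proof}
Write $U=U_j$ and $F=F(U)$. We shall lower $\sigma$ from $\sigma_j$ to
$\sigma_{j+1}$ in a bounded number of equal steps, each of length at least
$c(\log\ell_j)^{-2}$. Write $\lesssim$ for an inequality up to a factor
$\exp((\log\ell_j)^{3C_1})$, or a fixed power of it. Such a factor is at
most $\Eps_j^{-0.01}$. By \eqref{Eqn:Smooth}, one step allows us to take a
bounded number of derivatives at this cost, or to truncate at degree $M_j$
with relative error at most $\Eps_j^2$.

\emph{Step 1: The scalar equation.} For $f=(f_1,f_2)$ with the parities of
$F$, the function
\[
\cS f=\cN\cdot f_1-\cD\big(\beta(f_2-V\cdot f_1)\big)
\]
is odd. For real odd $\phi$ and $\omega'\in\R^d$, let
\[
\cL(\phi,\omega')=L_U(0)\phi+\cS(\partial_\omega F\,\omega').
\]
Let $1\le\sigma\le\sigma_j$. We construct a linear map $\cB$, defined on
real odd functions of degree at most $M_j$, such that
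$(\phi,\omega')=\cB f$ satisfies
\begin{equation}\label{Eqn:B}
\|\cL\cB f-f\|_\sigma\le\tfrac12\|f\|_\sigma,\qquad
\|\phi\|_\sigma+\Eps|\omega'|\lesssim\|f\|_\sigma .
\end{equation}
The norm is a weighted $\ell^1$ norm, so it is enough to treat
$f=\sin(p\cdot\theta)$. There are three cases.

Let $f=\sin\theta_l$. Since
$\partial_{\omega_l}F=-(\partial_{\theta_l}Y,\partial_{\theta_l}\psi)$,
Lemma~\ref{Lem:Recur}(a) gives
$\cS\partial_{\omega_l}F=2a_l\sin\theta_l+O(\Eps^{3/2})$. We take $\phi=0$
and $\omega'=\mathbf e_l/(2a_l)$, and recall that $a_l\ge\Eps/\ell_0$.

Let $1<|p|<p_*$. Since $K\notin\cE_*$, the number
$(\omega\cdot p)^2-\Omega(K^Tp)^2$ has modulus at least $\ell_0^{-C}$. We
take $\phi$ to be $f$ divided by this number, and $\omega'=0$. By
\eqref{Eqn:L:a} the relative error is at most $\Eps\ell_0^C$.

Let $p_*\le|p|\le M_j$. Then $2N_1\le|p|\le N_1^B/2$ for some level $s$
with $s_*<s\le M_j$, and $j(s)\le j$. Theorem~\ref{Thm:LD} and
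Lemma~\ref{Lem:Annulus} give a local inverse $b$ at $z_p$, with
$\|b\|_0\lesssim1$. Put $g=L_U(z_p)b-1$. Then $\|g\|_0\le1/4$, and
$\|g\|_\sigma\le\exp(C|p|^{1/8})$ by \eqref{Eqn:L:b}. Concavity gives
\[
|p+q|^{1/4}-|p|^{1/4}\le
\begin{cases}
|p|^{-1/12},&|q|\le|p|^{2/3},\\
|q|^{1/4}-\tfrac12|p|^{1/6},&|q|>|p|^{2/3}.
\end{cases}
\]
Hence $\|e_pg\|_\sigma\le\frac12\|e_p\|_\sigma$ and
$\|e_pb\|_\sigma\le2\|b\|_0\|e_p\|_\sigma$. The operator $L_U(0)$
preserves reality and parity. So we take $\phi$ to be the odd part of
$\operatorname{Im}(e_pb)$, and $\omega'=0$. This proves \eqref{Eqn:B}.

Now put $\Pi=\Pi_{M_j}$. By \eqref{Eqn:B}, $\Pi\cL\cB$ has an inverse of
norm at most $2$. Set $(\phi,\omega')=-\cB(\Pi\cL\cB)^{-1}\Pi\cS F$. The
function $\cL(\phi,\omega')+\cS F$ is $\lesssim\Eps\Eps_j$ and has only
modes above $M_j$. After lowering $\sigma$ we obtain
\[
\|\phi\|_\sigma+\Eps|\omega'|\lesssim\Eps\Eps_j,\qquad
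\|\cL(\phi,\omega')+\cS F\|_\sigma\lesssim\Eps\Eps_j^2 .
\]

\emph{Step 2: The full system.} Put
\[
f=-F-\partial_\omega F\,\omega',\qquad
\nu=\beta(f_2-V\cdot f_1-\cD\phi),\qquad\delta Y=\nu\,\ey/\cN_y,
\]
and $v'=(\delta Y,\phi+V\cdot\delta Y,\omega',0)$. Then
$\cD\nu-G(0)\phi-\cN\cdot f_1=\cL(\phi,\omega')+\cS F$. By
Lemma~\ref{Lem:Lin}(a), up to an error $\lesssim\Eps\Eps_j^2$,
\[
F+F'(U)v'=\Big(\sum_lr_lT_l,\ V\cdot\sum_lr_lT_l\Big).
\]
Here the $r_l$ are the tangential coordinates of the first component of
the left side, in the frame $T_1,\dots,T_n,\ey$. They are even, and
$\|r_l\|_\sigma\lesssim\Eps\Eps_j$.

The frequency of $U$ is $M_j$--Diophantine. So the equations
$\cD b_l+\delta\bc_l=-\Pi r_l$ have solutions with $b_l$ odd and
$\|b_l\|_\sigma+|\delta\bc|\lesssim\Eps\Eps_j$. Let $v''$ be the
corresponding variation in Lemma~\ref{Lem:Lin}(b). Then $v'+v''$ is
symmetric, its norm is $\lesssim\Eps_j$, and it leaves a residual
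$\lesssim\Eps\Eps_j^2$. We let $v$ be its truncation at degree $M_j$.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $\cK_\infty=\bigcap_j\cK_j$. The vector $v$ of
Proposition~\ref{Prop:Step} has $\cQ_j(v)\le\Eps_j^{3.8}$. So the first
inequality in \eqref{Eqn:Kj} holds on $\cK_j\setminus(\cE\cup\cE_*)$. By
Lemma~\ref{Lem:Recur}(c),
\[
|\cK\setminus\cK_\infty|\le|\cE|+|\cE_*|+\sum_j\Eps_j^{1/20}
\le C\ell_0^{-A}.
\]
For $K\in\cK_\infty$, Lemma~\ref{Lem:Recur}(a) shows that $U_j$ converges
in $\tn{\cdot}_1$ to a zero $U$ of $F$, with
$\tn{U-U_\lin}_1\le\Eps^{1/2}$. The norm $\|\cdot\|_1$ controls every
$C^m$ norm, and the diffeomorphism of \S~\ref{Sec:Lag} differs from the
identity by $O(\Eps)$ in every $C^m$. So \eqref{Eqn:Euler} gives the
required solution and estimates. If $h=\infty$, the condition
$\nabla\varphi\to0$ follows from the Fourier series below $y=-h_0$ by
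dominated convergence. Finally, $F$ commutes with translations of $\T^d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Main}]
It suffices to work on one cube $\cK$. For fixed $\Eps$ the iterates are
also rational in $a$, so the condition $K\in\cK_\infty$ defines a Borel
set of pairs $(a,K)$. Take $A=2$ and $\Eps=2^{-m}$. Let $f_m(K)$ be the
proportion of $a\in[\Eps/|\log\Eps|,\Eps]^d$ for which the condition
fails. By Fubini's theorem $\int f_m\,dK\le Cm^{-2}$, so $f_m\to0$ almost
everywhere. The rest of $[0,\Eps]^d$ has proportion $O(1/m)$. A general
$\Eps$ is handled by rounding it up to a power of two.

Let $d>n$. For almost every $K$, the map $x\mapsto Kx$ from $\R^n$ to
$\T^d$ is injective with dense image. For small $\Eps$, \eqref{Eqn:Main}
shows that each mode $e^{i\alpha_l}$ occurs in $\tilde\eta$. So no
nontrivial translation of $\T^d$ preserves $\tilde\eta$. This excludes
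spatial periods, and shows that a wave which is steady at velocity $v$
must have $\tilde\omega=Kv$. But for almost every $K$ the vector
$(\Omega(k_l))_l$ is not in the range of $K$. Indeed, the first $n$ rows
determine $v$, and $\Omega(k_{n+1})=k_{n+1}\cdot v$ holds only on a null
set. Hence $\tilde\omega$ is not in this range when $\Eps$ is small.
\end{proof}

\appendix

\section{Proof of the High--Frequency Estimate}\label{Sec:App}

We prove Proposition~\ref{Prop:High}. Put $M=s^8$ and $\Pi=\Pi_M$, so that
$\|f-\Pi f\|_0\le e^{-s^2}\|f\|_1$. Let $s^{C_0}/4\le R\le4e^s$. In Steps
1 and 2 the parameters are complex:
\begin{itemize}
\item $\|Y\|_{1,3}\le4C_*\Eps$, and $K$ and $\omega$ are bounded;
\item $\omega$ is within $s^{-C}$ of a real $s$--Diophantine vector, so
that the Diophantine inequalities hold with an extra factor $1/2$;
\item $\xi$ is within $cR$ of a real vector of length $R$, and
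$\kappa=(\xi\cdot\xi)^{1/2}$.
\end{itemize}
For $|q|\le M$, the square root associated with $\xi+K^Tq$ has real part
at least $R/2$. So on these modes the flat solution operators are
holomorphic and satisfy \eqref{Eqn:Flat} with $R$ in place of $\kappa$.

Put $\vartheta=\Eps+s^{C'}R^{-1/2}$, where $C'$ is large in terms of
$C_D$. Since $\ell_0<5s$, we can then take $C_0$ so large that
$\ell_0^{C_D}\vartheta=o(1)$ as $\Eps\to0$, uniformly in $s$ and $R$.

\medskip\noindent\textbf{Step 1: The DNO on an oscillating function.}
Let $w$ have degree at most $M$, with $\|w\|_1\le1$. Define
\[
W=\kappa^{1/2}(1+w),\qquad\mu_*=\hat W_0,\qquad
S=(\omega\cdot\partial_\theta)^{-1}(W-\mu_*),\qquad\cA=\nabla_0(\chi S),
\]
where $S$ has mean zero. Then $\|\cA\|_1\le s^CR^{1/2}\le\vartheta R$. Put
$g=(I+Q)(\nabla_\xi u+i\cA u)$. The function $e^{i\chi S}u$ solves the
homogeneous equation in \eqref{Eqn:BVP} exactly when
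$(\nabla_\xi+i\cA)\cdot g=0$. We solve instead the truncated problem
\begin{equation}\label{Eqn:Trunc}
\nabla_\xi\cdot\big(\nabla_\xi u+\Pi(g-\nabla_\xi u)\big)
+\Pi(i\cA\cdot g)=0,\qquad u|_{y=0}=1,
\end{equation}
with the usual bottom condition and $u$ of degree at most $M$. Such $u$
satisfy $R\|u\|_1\le C\|\nabla_\xi u\|_1$, and hence
\[
\|g-\nabla_\xi u\|_1+R^{-1}\|\cA\cdot g\|_1
\le C\vartheta\|\nabla_\xi u\|_1 .
\]
By \eqref{Eqn:Flat}, a Neumann series solves \eqref{Eqn:Trunc}. The
function $\cG(w)=\ey\cdot g|_{y=0}$ is holomorphic in $w$ and the
parameters, and $\|\cG(w)-\kappa\|_1\le C\vartheta R$.

\medskip\noindent\textbf{Step 2: The dispersion relation.}
Let $Z(w)=\beta W^2+D(\beta W)-\cG(w)$. The equation $\Pi Z(w)=0$ is the
fixed point equation
\begin{equation}\label{Eqn:Fix}
w=w-\frac{\Pi Z(w)}{2\kappa}=-\tfrac12\Pi(w^2)+O(\vartheta).
\end{equation}
The remainder is holomorphic and $O(\vartheta)$ on the ball $\|w\|_1<1$.
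By Cauchy's estimate, the right side is a contraction with constant $1/2$
on the ball of radius $1/4$. The fixed point is holomorphic in the
parameters, and
\begin{equation}\label{Eqn:S}
\|w\|_1\le C\vartheta,\qquad\|Z(w)\|_0\le CRe^{-s^2},\qquad
\|S\|_{1/2,k}\le C_k\ell_0^{C_D}\vartheta R^{1/2}=o(R^{1/2}).
\end{equation}
In particular $\mu_*$ is holomorphic and $O(R^{1/2})$. By uniqueness of
the fixed point, it does not depend on the parameter domain used to
construct it.

Consider the real $(\omega,K,\xi)$ with $\omega$ bounded and
$s$--Diophantine, $K\in\cK$, and $s^{C_0}/2\le|\xi|\le2e^s$. Cover them by
boxes $\cU$ with sides $s^{-C}$ in $(\omega,K)$ and comparable to $c|\xi|$
in $\xi$. We choose each box inside one of the above complex domains,
shrunk about its center by a factor of four. There are $O(s)$ dyadic
values of $|\xi|$, so $s^C$ boxes suffice. On each box let $\mu$ be the
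real part of the Taylor polynomial of $\mu_*$ of order $Cs^2$, taken at
that center and at $Y=0$. Cauchy's estimates give \eqref{Eqn:mu} and
\begin{equation}\label{Eqn:muapp}
|\mu-\operatorname{Re}\mu_*|\le e^{-s^2}.
\end{equation}

\medskip\noindent\textbf{Step 3: The function $S$ is almost real.}
From now on the parameters are real. Define $\cG^0(w)$ as in Step 1, with
the same $\cA$, but without $\Pi$ and with $(i\xi,\partial_y)$ in place of
$\nabla_\xi$. The same Neumann series applies. For each $\theta$, the
problem is now an ordinary differential equation in $y$. If $w$ is real,
then multiplying by $\bar u$ and integrating gives
\[
\cG^0(w)=\int_{-h}^0(I+Q)X\cdot\bar X\,dy\in\R,\qquad
X=(i\xi u,\partial_yu)+i\cA u .
\]
By Cauchy's estimate, replacing $\xi+K^Tq$ by $\xi$ for $|q|\le M$ changes
the flat operators by a relative amount $O(M/R)$. Removing $\Pi$ from
\eqref{Eqn:Trunc} leaves a relative residual $O(e^{-s^2/4})$ in
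$\|\cdot\|_{3/4}$. Hence $\|\cG(w)-\cG^0(w)\|_{3/4}\le CM$. At the fixed
point we also have $\|D(\beta W)\|_{3/4}\le C\vartheta R^{1/2}$.

Replace $Z$ in \eqref{Eqn:Fix} by $\beta W^2-\cG^0(w)$. The resulting map
is a contraction for $\|\cdot\|_{3/4}$ which preserves real functions, so
its fixed point is real. It moves $w$ by at most $C\vartheta R^{-1/2}$.
Therefore $\|\operatorname{Im}w\|_{3/4}\le C\vartheta R^{-1/2}$, and
\begin{equation}\label{Eqn:ImS}
\|\operatorname{Im}S\|_0\le C\ell_0^{C_D}\vartheta\le1 .
\end{equation}

\medskip\noindent\textbf{Step 4: Quasimodes.}
By \eqref{Eqn:S} and \eqref{Eqn:ImS}, the $\theta$--derivatives of
$e^{i\chi S}$ up to order $d+1$ are bounded by $R^C$. So
$\|e^{i\chi S}\|_0\le R^C$. Let $r^1=(I-\Pi)(g-\nabla_\xi u)$ and
$r^0=(I-\Pi)(i\cA\cdot g)$. Then $e^{i\chi S}u$ solves \eqref{Eqn:BVP}
with
\[
\psi=e^{iS},\qquad f^1=-e^{i\chi S}r^1,\qquad
f^0=e^{i\chi S}(i\cA\cdot r^1-r^0).
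\]
These sources are $O(R^Ce^{-s^2})$ in $\|\cdot\|_0$. By
Lemma~\ref{Lem:Ell}, $G(\xi)e^{iS}=e^{iS}\cG(w)+O(R^Ce^{-s^2})$. Since
$(\tau+D)e^{iS}=(W+\tau-\mu_*)e^{iS}$, the bound on $Z(w)$ gives
\begin{equation}\label{Eqn:Quasi}
L_U(\tau,\xi)e^{iS}=(\tau-\mu_*)\gamma\,e^{iS}+O(R^Ce^{-s^2}),\qquad
\gamma=\beta(2W+\tau-\mu_*)+D\beta .
\end{equation}

\medskip\noindent\textbf{Step 5: Superposition.}
Let $z$ be as in the proposition, and let $R=|\xi|$. Complex conjugation
takes $L_U(z)$ to $L_U(-z)$, so we may assume that $\tau\ge0$. Put
$\rho=c_0R^{1/2}$, where $c_0$ is a small constant. For $|q|\le\rho$, let
$S_q$, $\mu_q$ and $\gamma_q$ be the values of $S$, $\mu_*$ and $\gamma$
at the phase $z+z_q$. Cauchy's estimate in $\xi$ and \eqref{Eqn:S} give
$\|S_q-S_0\|_{1/2}=o(1)$. In the same norm,
$\gamma_q=(\tau+R^{1/2})(1+O(c_0)+o(1))$. Hence
\[
f_q=\frac{e^{i(S_q-S_0)}\gamma_q}{\tau+R^{1/2}}
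\qquad\text{satisfies}\qquad\|f_q-1\|_{1/2}\le\tfrac12 .
\]
Define $Te_q=e_qf_q$ for $|q|\le\rho$, and $Te_q=e_q$ otherwise. Consider
the $\ell^1$ space with weight $\exp(\frac12(|p|-\rho/2)_+^{1/4})$. A shift
by $q$ multiplies this weight by at most $\exp(\frac12|q|^{1/4})$. So
$\|T-I\|\le1/2$ on this space.

For $|\operatorname{Im}\theta|\le1/M$, \eqref{Eqn:S} and \eqref{Eqn:ImS}
give $|\operatorname{Im}S_q|\le1+\rho/(4M)$. The $p$--th Fourier
coefficient of $e^{\pm iS_q}$ is always $O(1)$, and by shifting contours
it is at most $Ce^{-|p|/(2M)}$ for $|p|\ge\rho/2$. For large $C_0$ it
follows that $e^{-iS_0}$ has weighted norm at most $R^C$. The same is true
of
\[
T^{-1}e^{-iS_0}=\sum_qx_qe_q .
\]
In particular $\sum_q|x_q|\le R^C$ and
$\sum_{|q|>\rho}|x_q|\le R^Ce^{-s^2}$. Now set
\[
b=\sum_{|q|\le\rho}
\frac{x_q\,e_q\,\Pi_\rho e^{iS_q}}
{(\tau+R^{1/2})(\tau+\omega\cdot q-\mu_q)} .
\]
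By the hypothesis and \eqref{Eqn:muapp},
$|\tau+\omega\cdot q-\mu_q|\ge\delta/2$. So $b$ has size at most
$R^C/\delta$ and degree at most $2\rho\le R^{1/2}$. The truncation
$\Pi_\rho$ changes $e^{iS_q}$ by at most $R^Ce^{-s^2}$ in
$\|\cdot\|_{0,2}$. Thus \eqref{Eqn:Cov} and \eqref{Eqn:Quasi} give
\[
L_U(z)b=e^{iS_0}\sum_{|q|\le\rho}x_qe_qf_q+O(R^C\delta^{-1}e^{-s^2})
=1+O(R^C\delta^{-1}e^{-s^2}).
\]
Since $R\le e^s$ and $\delta\ge\exp(-s^{3/2})$, the error is at most
$e^{-s}$. \qed

\begin{thebibliography}{99}\small

\bibitem{ABZ} T.~Alazard, N.~Burq and C.~Zuily, Cauchy theory for the
gravity water waves system with non-localized initial data, \emph{Ann.
Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016).

\bibitem{BBHM} P.~Baldi, M.~Berti, E.~Haus and R.~Montalto, Time
quasi-periodic gravity water waves in finite depth, \emph{Invent. Math.}
214 (2018).

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in Real
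Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{Berti} M.~Berti, Long time dynamics of space periodic water
waves, arXiv:2512.22115.

\bibitem{BFM} M.~Berti, L.~Franzoi and A.~Maspero, Pure gravity traveling
quasi-periodic water waves with constant vorticity, \emph{Comm. Pure Appl.
Math.} 77 (2024).

\bibitem{B05} J.~Bourgain, \emph{Green's Function Estimates for Lattice
Schr\"odinger Operators and Applications}, Princeton University Press,
2005.

\bibitem{B07} J.~Bourgain, Anderson localization for quasi-periodic
lattice Schr\"odinger operators on $\Z^d$, $d$ arbitrary, \emph{Geom.
Funct. Anal.} 17 (2007).

\bibitem{CW} W.~Craig and C.~E.~Wayne, Newton's method and periodic
solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46
(1993).

\bibitem{FG} R.~Feola and F.~Giuliani, Quasi-periodic traveling waves on
an infinitely deep perfect fluid under gravity, \emph{Mem. Amer. Math.
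Soc.} 295 (2024).

\bibitem{FMT} R.~Feola, R.~Montalto and S.~Terracina, Time quasi-periodic
three-dimensional traveling gravity water waves, arXiv:2509.10318.

\bibitem{GM} M.~D.~Groves and A.~Mielke, A spatial dynamics approach to
three-dimensional gravity-capillary steady water waves, \emph{Proc. Roy.
Soc. Edinburgh Sect. A} 131 (2001).

\bibitem{HXC} B.~He, H.~Xiao and J.~Cao, Spatially quasiperiodic
gravity--capillary travelling waves in infinite depth, arXiv:2612.10925.

\bibitem{IWZ} M.~Ifrim, J.~Wilkening and X.~Zhao, Local well-posedness of
spatially quasiperiodic gravity water waves in two dimensions,
arXiv:2603.23908.

\bibitem{IK} G.~Iooss and K.~Kirchg\"assner, Water waves for small surface
tension: an approach via normal form, \emph{Proc. Roy. Soc. Edinburgh
Sect. A} 122 (1992).

\bibitem{IP1} G.~Iooss and P.~Plotnikov, Small divisor problem in the
theory of three-dimensional water gravity waves, \emph{Mem. Amer. Math.
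Soc.} 200 (2009).

\bibitem{IP2} G.~Iooss and P.~Plotnikov, Asymmetrical three-dimensional
travelling gravity waves, \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{JLS} S.~Jitomirskaya, W.~Liu and Y.~Shi, Anderson localization
for multi-frequency quasi-periodic operators on $\Z^d$, \emph{Geom. Funct.
Anal.} 30 (2020).

\bibitem{Lannes} D.~Lannes, Well-posedness of the water-waves equations,
\emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem{Levin} B.~Ya.~Levin, \emph{Distribution of Zeros of Entire
Functions}, revised ed., Amer. Math. Soc., 1980.

\bibitem{LH} M.~S.~Longuet-Higgins, The effect of non-linearities on
statistical distributions in the theory of sea waves, \emph{J. Fluid
Mech.} 17 (1963).

\bibitem{MF} P.~A.~Madsen and D.~R.~Fuhrman, Third-order theory for
bichromatic bi-directional water waves, \emph{J. Fluid Mech.} 557 (2006).

\bibitem{Newman} D.~J.~Newman, Rational approximation to $|x|$,
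\emph{Michigan Math. J.} 11 (1964).

\bibitem{NR} D.~P.~Nicholls and F.~Reitich, A new approach to analyticity
of Dirichlet--Neumann operators, \emph{Proc. Roy. Soc. Edinburgh Sect. A}
131 (2001).

\bibitem{NWZ} D.~P.~Nicholls, J.~Wilkening and X.~Zhao, Analyticity and
stable computation of Dirichlet--Neumann operators for Laplace's equation
under quasiperiodic boundary conditions in two and three dimensions,
arXiv:2410.19296.

\bibitem{NCG} F.~Nouguier, B.~Chapron and C.-A.~Gu\'erin, Second-order
Lagrangian description of tri-dimensional gravity wave interactions,
\emph{J. Fluid Mech.} 772 (2015).

\bibitem{Wang} W.-M.~Wang, Infinite energy quasi-periodic solutions to
nonlinear Schr\"odinger equations on $\R$, arXiv:1908.11627.

\bibitem{WZ1} J.~Wilkening and X.~Zhao, Quasi-periodic travelling
gravity--capillary waves, \emph{J. Fluid Mech.} 915 (2021).

\bibitem{WZ2} J.~Wilkening and X.~Zhao, Spatially quasi-periodic water
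waves of infinite depth, \emph{J. Nonlinear Sci.} 31 (2021).

\end{thebibliography}

\end{document}
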